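# Filament Dynamics of Scroll Waves in Parabolic Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of $u_t=A\triangle u+f(u)$, $x\in\mathbb R^3$, which arise when a planar rotating wave is placed along a large closed curve, the filament. Formal asymptotics due to Keener and to Biktashev, Holden and Zhang predict that the filament moves by a combination of curve shortening flow and binormal flow. We prove this law, together with the equation for the twist, assuming spectral stability of the straight scroll wave. The results cover arbitrary knots and links of size $\varepsilon^{-1}$ on the full time scale $\varepsilon^{-2}$. For localized rotating waves, every initial perturbation of small uniform size $\delta$ leads to a uniform error $O(\delta+\varepsilon)$. For Archimedean spirals in general systems, the law holds until a disturbance from outside reaches a tube of radius $O(|\log\varepsilon|)$ around the filament. For the complex Ginzburg–Landau equation with fixed small twist parameter we show that this does not happen, although the emitted waves collide. There the phase singularity of the solution in $\mathbb R^3$ follows the curve shortening flow.

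## 1. Introduction

We are concerned with three-dimensional patterns of reaction-diffusion systems
$$u_t=A\triangle u+f(u),\qquad x\in\mathbb R^3,\ t>0,\tag{1.1}$$
where $u(x,t)\in\mathbb R^m$, $A\in\mathbb R^{m,m}$, and $f$ is smooth. Their building block is a planar rotating wave
$$u_\star(y,t)=W(y,\omega t),\qquad W(y,\vartheta)=v_\star(R_{-\vartheta}y),\qquad y\in\mathbb R^2,\tag{1.2}$$
with $R_\vartheta$ the rotation by the angle $\vartheta$. The profile $v_\star$ is either localized or an Archimedean spiral. Planar stability is governed by the Ornstein–Uhlenbeck operator
$$\mathcal L=A\triangle+\omega\partial_\varphi+Df(v_\star),\tag{1.3}$$
whose spectrum is analyzed in [4, 5] for localized waves and in [22] for spirals.

Regarded as a function on $\mathbb R^3$, the wave (1.2) is a *straight scroll wave*. The waves observed in three dimensions are usually not straight. They rotate around a curved *filament*, which may be a ring or a knot, and this filament moves. Keener [19] and Biktashev, Holden and Zhang [7] found by formal perturbation theory that a weakly curved filament with unit tangent $n_0$ and curvature vector $\mathbf k$ has the velocity
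$$\gamma_1\mathbf k+\gamma_2\,n_0\times\mathbf k.\tag{1.4}$$
The *filament tension* $\gamma_1$ and the drift coefficient $\gamma_2$ are computed from the adjoint eigenfunctions of $\mathcal L$. This law underlies the theory of scroll waves in chemical and cardiac media, see [6]. To our knowledge no proof of it has been published.

The aim of this paper is to prove (1.4) for times on which the filament travels a distance comparable to its size. There are three obstacles. The system has neither an energy nor a comparison principle. A filament of size $\varepsilon^{-1}$ perturbs the linearization by $O(\varepsilon)$, but must be followed for times $O(\varepsilon^{-2})$. Finally, a spiral emits waves, and the waves emitted by a closed filament necessarily collide.

## 2. Assumptions and main results

### 2.1. Assumptions

**Assumption 2.1.** The system satisfies

- **(A1)** $\operatorname{Re}\sigma(A)>0$ and $f\in C^\infty(\mathbb R^m,\mathbb R^m)$.

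Let (1.2) be a bounded solution with $\omega>0$ and period $T_\star=2\pi/\omega$. By parabolic regularity all derivatives of $W$ are bounded. We write $J=R_{\pi/2}$ and $\partial_\varphi=Jy\cdot\nabla_y$, so that $\partial_\vartheta W=-\partial_\varphi W$.

**Assumption 2.2.** The profile satisfies one of the conditions

- **(A2$_{\rm loc}$)** $v_\star(y)\to v_\infty\in\mathbb R^m$ as $|y|\to\infty$;
- **(A2$_{\rm sp}$)** in polar coordinates, $v_\star(r,\varphi)-u_\infty(k_\star r+\varphi+\theta_\star(r))\to0$ uniformly as $r\to\infty$, where $k_\star\ne0$, $\theta_\star'(r)\to0$, and $u_\infty$ is smooth, $2\pi$-periodic and nonconstant.

In the *localized case* we put $\eta_\star=0$ and $I=\{0\}$. In the *spiral case* we fix some $\eta_\star>0$ and put $I=(0,\eta_\star]$.

The linearized operator, acting on functions that are $2\pi$-periodic in $\vartheta$, is
$$\mathcal P=\omega\partial_\vartheta-A\triangle_y-Df(W).$$
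It annihilates $\Phi_1=-\partial_1W$, $\Phi_2=-\partial_2W$ and $\Phi_3=\partial_\vartheta W$. For $Z\in\mathbb R^3$ we write $Z\cdot\Phi=\sum Z_j\Phi_j$, and we identify $\mathbb R^2$ with $\mathbb R^2\times\{0\}$. Perturbations with wavenumber $\nu$ along the straight filament solve
$$v_t=A\triangle_yv-\nu^2Av+Df(W(y,\omega t))v.\tag{2.1}$$
Let $M(\nu)$ be the time-$T_\star$ map of (2.1), and let $L^2_\eta$ be the space with norm $\|e^{-\eta|y|}v\|_{L^2(\mathbb R^2)}$.

**Assumption 2.3.** For every $\eta\in I$ the following holds in $L^2_\eta$:

- **(A3)** $\sigma(M(0))$ consists of a compact subset of the open unit disc and the eigenvalue $1$, whose generalized eigenspace has the basis $\Phi_j(\cdot,0)$, $j=1,2,3$;
- **(A4)** $\sigma(M(\nu))$ lies in the open unit disc for all $\nu\in\mathbb R\setminus\{0\}$.

Since $M(0)=e^{T_\star\mathcal L}$, the *planar stability condition* (A3) is the semigroup form of the usual requirement that $\mathcal L$ has only the symmetry eigenvalues $0,\pm i\omega$ and otherwise stable spectrum, cf. [4]. For spirals the weight is needed to move the essential spectrum off the imaginary axis, see [22]. The *transverse stability condition* (A4) is the one tested numerically in [16].

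By (A3) the adjoint equation has periodic solutions $\Psi_j(y,\vartheta)$, the *response functions*, with $\int\Psi_i^\top\Phi_j\,dy=\delta_{ij}$. They do not depend on $\eta\in I$, because the spectral projection is $\lim_{n\to\infty} M(0)^n$. Define
$$\Pi F=(\Pi_jF)_{j=1}^3,\qquad \Pi_jF=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\mathbb R^2}\Psi_j^\top F\,dy\,d\vartheta .$$
Rotational symmetry (Lemma 3.2) gives real numbers $\gamma_0,\dots,\gamma_3$ with
$$\Pi\big(A(Z\cdot\Phi)\big)=\mathcal BZ,\qquad \mathcal B=\operatorname{diag}(\gamma_1I_2+\gamma_2J,\ \gamma_0),\qquad \Pi(A\partial_\vartheta^2W)=\gamma_3e_3 .\tag{2.2}$$
A further coefficient $\gamma_4$ is defined in (4.4).

**Assumption 2.4.** The coefficients satisfy

- **(A5)** $\gamma_0>0$ and $\gamma_1>0$.

If $A$ is a positive multiple of the identity, then (A4) and (A5) follow from (A3).

**Definition 2.5.** Let $\Sigma$ be a finite union of circles. Let $X(\cdot,\tau):\Sigma\to\mathbb R^3$, $0\le\tau\le\tau_1$, be a smooth family of embeddings with images $\Gamma(\tau)$, arclength $\ell$ and tangent $n_0=\partial_\ell X$. Let $N=(n_1,n_2)$ be a smooth orthonormal normal frame with $n_0=n_1\times n_2$. Its *curvature* and *twist* are $\kappa=N^\top\partial_\ell n_0\in\mathbb R^2$ and $\varpi=n_2\cdot\partial_\ell n_1$. We call $(X,N)$ a *solution of the filament law* if
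$$\partial_\tau X=\gamma_1\partial_\ell n_0+\gamma_2\,n_0\times\partial_\ell n_0,\qquad n_2\cdot\partial_\tau n_1=\gamma_0\partial_\ell\varpi+\gamma_3\varpi^2+\gamma_4|\kappa|^2.\tag{2.3}$$

Under (A5) the first equation is strongly parabolic for normal graphs. The second is a scalar viscous Hamilton–Jacobi equation for the angle of the frame. Hence every smooth framed link generates a solution for some $\tau_1>0$.

We fix such a solution and enlarge it to $\Gamma^\varepsilon(t)=\varepsilon^{-1}\Gamma(\varepsilon^2t)$. Put $r(x,t)=\operatorname{dist}(x,\Gamma^\varepsilon(t))$. For a small $r_0>0$, the formula
$$x=\varepsilon^{-1}X(\cdot,\varepsilon^2t)+N(\cdot,\varepsilon^2t)y,\qquad |y|=r\le r_0/\varepsilon,\tag{2.4}$$
defines tubular coordinates on $\Sigma\times\{|y|\le r_0/\varepsilon\}$. In them the *curved scroll wave* is
$$U^\varepsilon(x,t)=W(y,\omega t).$$
Let $\beta:\mathbb R\to[0,1]$ be smooth, with $\beta=1$ on $(-\infty,\frac12]$ and $\beta=0$ on $[1,\infty)$. In the localized case we extend $U^\varepsilon$ to $\mathbb R^3$ by replacing it with $v_\infty+\beta(\varepsilon r/r_0)(U^\varepsilon-v_\infty)$.

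### 2.2. Outline and main results

In Section 3 we study the linearization at the straight scroll wave. In Section 4 we derive (2.3) and construct approximate solutions. In Section 5 we prove the following two theorems. Initial data are always bounded and uniformly continuous.

**Theorem 2.6 (Filament law for localized rotating waves).** *Assume (A1), (A2$_{\rm loc}$) and (A3)–(A5), and let $(X,N)$ solve the filament law on $[0,\tau_1]$. Then there are $C,\delta_0,\varepsilon_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and $\delta:=\|u_0-U^\varepsilon(\cdot,0)\|_{L^\infty}\le\delta_0$, then the solution of (1.1) with $u(\cdot,0)=u_0$ exists up to time $\tau_1\varepsilon^{-2}$, and*
$$\|u(\cdot,t)-U^\varepsilon(\cdot,t)\|_{L^\infty(\mathbb R^3)}\le C(\delta+\varepsilon),\qquad 0\le t\le\tau_1\varepsilon^{-2}.$$

During this time the filament travels a distance of order $\varepsilon^{-1}$ and the wave performs of order $\varepsilon^{-2}$ revolutions. The theorem locates both the position and the phase up to $O(\delta+\varepsilon)$.

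In the spiral case we put
$$R_\varepsilon=3\eta_\star^{-1}\log(1/\varepsilon),$$
and we call $x\mapsto u_\infty(k\cdot x+\theta)$, with $|k|=|k_\star|$ and $\theta\in\mathbb R$, a *plane wave*. A spiral can be overrun by a faster source elsewhere in the medium, so some condition on the surroundings is needed. We only ask that the solution looks locally like a plane wave, of any phase and direction, at distance $R_\varepsilon$.

**Theorem 2.7 (Filament law for Archimedean spirals).** *Assume (A1), (A2$_{\rm sp}$) and (A3)–(A5). Let $(X,N)$ solve the filament law on $[0,\tau_1]$, and let $0<\alpha\le1$. Then there are $C,K,\delta_2,\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, and let $u$ solve (1.1) for $r\le R_\varepsilon+K$ and $0\le t\le t^*\le\tau_1\varepsilon^{-2}$. Suppose that*

*a) $|u-U^\varepsilon|\le\delta\le\varepsilon^\alpha$ for $t=0$ and $r\le R_\varepsilon$;*

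*b) for all $t\le t^*$ and all $x$ with $r(x,t)=R_\varepsilon$, the function $u(\cdot,t)$ is uniformly within $\delta_2$ of some plane wave on the ball $B_K(x)$.*

*Then, for $0\le t\le t^*$,*
$$|u-U^\varepsilon|\le C(\delta+\varepsilon)e^{\eta_\star r}\quad\text{for }r\le R_\varepsilon,\tag{2.5}$$
*and $|u-U^\varepsilon|\le C\varepsilon^{\alpha/4}$ for $r\le R_\varepsilon/2$.*

The conclusion still holds at the first time at which b) is about to fail. Thus b) cannot fail because the filament leaves its predicted path.

In Section 6 we remove condition b) for the complex Ginzburg–Landau equation
$$u_t=\triangle u+(1+iq)(1-|u|^2)u,\qquad u\in\mathbb C,\quad 0<q\le1.\tag{2.6}$$
We consider one-armed spirals
$$W=\exp\big(a_\star(r)+i(\phi_\star(r)-\varphi+\vartheta)\big),\qquad \omega=qk_\star^2,\tag{2.7}$$
with $e^{2a_\star}\to1-k_\star^2$ and $\phi_\star'\to-k_\star<0$ as $r\to\infty$, whose only zero is a nondegenerate one at the origin. Such spirals exist for all small $q>0$ by [20]. By [1] they satisfy $k_\star=O(q^{-1}e^{-\pi/(2q)})$, so that $k_\star/q\to0$ as $q\to0$. For (2.6) we have $\gamma_0=\gamma_1=1$ and $\gamma_2=0$, so $\Gamma$ moves by curve shortening flow.

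To define data on all of $\mathbb R^3$, suppose there is a smooth map $\mathsf e:\mathbb R^3\setminus\Gamma(0)\to S^1\subset\mathbb C$ which equals $e^{-i\varphi}$ near $\Gamma(0)$ and $1$ near infinity. Such a map exists if $n_1$ points along a Seifert surface, and every oriented link has such a framing. With $r_0$ small, put
$$U_0^\varepsilon(x)=\exp\big(a_\star(\mathsf d)+i\phi_\star(\mathsf d)\big)\,\mathsf e(\varepsilon x),\qquad \mathsf d(x)=\int_0^{r(x,0)}\beta(\varepsilon r'/r_0)\,dr'.$$
This function equals $U^\varepsilon(\cdot,0)$ for $r\le r_0/(2\varepsilon)$.

**Theorem 2.8 (Scroll waves of the Ginzburg–Landau equation).** *There is an absolute constant $c_0>0$ with the following property. Let the spiral (2.7) satisfy $k_\star\le c_0q$, and let (A3) hold with $\eta_\star=qk_\star$. Let $(X,N)$ solve the filament law on $[0,\tau_1]$, and let $\mathsf e$ be as above. Then there are $C,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $\delta:=\|u_0-U_0^\varepsilon\|_{L^\infty(\mathbb R^3)}\le\varepsilon^{1/2}$, the solution of (2.6) in $\mathbb R^3$ with $u(\cdot,0)=u_0$ satisfies (2.5) for all $0\le t\le\tau_1\varepsilon^{-2}$. For $1\le t\le\tau_1\varepsilon^{-2}$, the entire zero set of $u(\cdot,t)$ is a smooth link isotopic to $\Gamma^\varepsilon(t)$ and within Hausdorff distance $C(\delta+\varepsilon)$ of it.*

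Here $q$ is fixed while $\varepsilon\to0$. The filament is therefore much larger than the wavelength, and the far field contains collisions between different parts of the emitted wave.

**Remarks 2.9.**

a) (Rings and knots). In each theorem a circular filament shrinks according to $R(t)^2=R(0)^2-2\gamma_1t$ and drifts along its axis with speed $|\gamma_2|/R$. Every link type occurs and persists for a time proportional to the square of its size.

b) (Limitations). The spectral conditions are hypotheses, and we do not verify them for a specific system. For general spirals we do not prove condition b) of Theorem 2.7. Negative tension and reconnection are not treated.

The idea of proof for Theorems 2.6 and 2.7 is to proceed in time steps of fixed large length. After each step the neutral part of the error is absorbed into a small displacement and phase shift of the filament. These shifts evolve by a linear parabolic system on the curve. The approximate solution is built so that they re-enter the error only through terms which are integrable in time.

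For Theorem 2.8 we also need a bound on the local wavenumber which is uniform in time and holds across collisions. We obtain it by testing against the solution of an adjoint equation and controlling the Fisher information of that solution.

We close with related work. The law (2.3) is due, at the formal level, to [19, 7]. Higher-order terms, including the curvature correction of the frequency, are derived in [9], and the Ginzburg–Landau coefficients in [15], see also [2].

Rigorous filament laws are known for variational problems, in which the vortices emit no waves. We refer to [3, 17] for the real Ginzburg–Landau equation and to [8] for the Gross–Pitaevskii equation. Nonlinear stability of planar localized rotating waves is proved in [4], and [5] provides spectral theory for such waves in higher dimensions.

Several tools are borrowed. Modulating the position of a wave comes from the stability theory of planar fronts [18]. The Cole–Hopf transform for nonlocalized phase perturbations is used in [10, 21]. The adjoint method for gradient bounds is due to Evans [12], who applies it to scalar Hamilton–Jacobi equations.

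## 3. Linear estimates at the straight scroll wave

All solutions below stay in a fixed ball, so we may assume that $f$ and its derivatives are bounded. We use the standard theory of parabolic systems [11, 14]. In particular, for bounded $Q$ the evolution operator of $v_t=A\triangle v+Qv$ has a kernel with Gaussian bounds. The constants depend only on $A$, on $\sup|Q|$ and on the length of the time interval.

### 3.1. Weighted supremum norms and the cell problem

Let $X_\eta$ be the space with norm $\operatorname{ess\,sup}e^{-\eta|y|}|v(y)|$.

**Lemma 3.1 (Spectra in supremum norms).** *For $\eta\in I$, conditions (A3) and (A4) hold in $X_\eta$, and $|\Psi_j|\le Ce^{-(\eta+\mu)|y|}$ for some $\mu>0$. In the localized case (A3) also holds in $X_{-\mu}$ for all small $\mu>0$, and $W-v_\infty$ decays exponentially with all derivatives.*

*Proof.* We use the Combes–Thomas argument. The operator $M=e^{-\eta|y|}M(\nu)e^{\eta|y|}$ has a Gaussian kernel bound. Conjugating it by $e^{\mu|y-y_0|}$ changes it by $O(\mu)$ in operator norm on $L^2$, uniformly in $y_0$. If $\lambda\neq0$ is in the $L^2$-resolvent set, the conjugated resolvents therefore stay bounded for small $\mu$. It follows that
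$$(\lambda-M)^{-1}-\lambda^{-1}=\lambda^{-2}\big(M+M(\lambda-M)^{-1}M\big)$$
has a kernel of size $O(e^{-\mu|y-y'|})$, locally uniformly in $\lambda$. This kernel also defines the resolvent on $L^\infty$, and on $L^\infty$ with a sufficiently small exponential weight.

The Riesz projection at $\lambda=1$, $\nu=0$ has the kernel $\sum_je^{-\eta|y|}\Phi_j(y,0)\Psi_j(y',0)^\top e^{\eta|y'|}$, which obeys the same bound. Linear independence gives $|\Psi_j|\le Ce^{-(\eta+\mu)|y|}$ and $|\Phi_j|\le Ce^{(\eta-\mu)|y|}$. For $\eta=0$, the last claim follows by integration and parabolic regularity. ∎

We define a class $\mathcal X$ of smooth functions of $(y,\vartheta)$, periodic in $\vartheta$.

- In the localized case all derivatives are $O(e^{-\mu|y|})$ for some $\mu>0$.
- In the spiral case all derivatives are $O(e^{\eta|y|})$ for every $\eta>0$.

This class contains the $\Phi_j$. It is closed under products, and under multiplication by polynomials in $y$ and by smooth functions of $W$. The letter $\chi(y)$ denotes a generic bound of the corresponding type.

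**Lemma 3.2 (Cell problem).** *For $F\in\mathcal X$, the equation $\mathcal PU=F$ has a solution in $\mathcal X$ if and only if $\Pi F=0$. Exactly one solution, denoted $\mathcal P^{-1}F$, satisfies $\Pi U=0$. With $(\mathcal R_\gamma F)(y,\vartheta)=F(R_{-\gamma}y,\vartheta-\gamma)$ we have*
$$\Pi\mathcal R_\gamma=\operatorname{diag}(R_\gamma,1)\,\Pi,\qquad \Pi(A\partial_i\Phi_j)=0\quad(i=1,2,\ j=1,2,3).\tag{3.1}$$
*In particular, (2.2) holds.*

*Proof.* By variation of constants, periodicity means $(1-M(0))U(\cdot,0)=F_1$. Here $F_1$ is the solution at time $T_\star$ of the forced problem with zero data, and its neutral component is $T_\star\Pi F$. Lemma 3.1 gives solvability and uniqueness in each admissible $X_\eta$. By uniqueness the solution does not depend on $\eta$, and regularity puts it in $\mathcal X$.

Thus $\Pi$ is the only linear map on $\mathcal X$ which vanishes on $\mathcal P\mathcal X$ and sends $Z\cdot\Phi$ to $Z$. The map $\mathcal R_\gamma$ commutes with $\mathcal P$, fixes $W$ and $\Phi_3$, and rotates $(\Phi_1,\Phi_2)$. This gives the first identity in (3.1), and hence the form of (2.2). The second identity follows from $\mathcal P(y_i\Phi_j)=-2A\partial_i\Phi_j$. ∎

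### 3.2. Diffusion along the filament

Let $\mathcal S(t,t')$ be the evolution operator of $v_t=A\triangle v+Df(W(y,\omega t))v$ for $(y,s)\in\mathbb R^2\times\mathbb R$. Put
$$(Pv)(s)=\Big(\int\Psi_j(y,0)^\top v(y,s)\,dy\Big)_{j=1}^3 .$$

**Lemma 3.3 (Diffusive decomposition).** *Let $\eta\in I$ and $\|v\|_\eta=\operatorname{ess\,sup}_{y,s}e^{-\eta|y|}|v|$. Then $\|\mathcal S(t,t')v\|_\eta\le C\|v\|_\eta$ for all $t\ge t'$. For $t=nT_\star$, $n\ge1$,*
$$\big\|\mathcal S(t,0)v-(e^{t\mathcal B\partial_s^2}Pv)\cdot\Phi(y,0)\big\|_\eta\le Ct^{-1}\|v\|_\eta .$$

*Proof.* It suffices to prove the second estimate for large $n$. The operator in question is the Fourier multiplier in $s$ with the entire symbol
$$E_n(\nu)=M(\nu)^n-\Phi\,e^{-t\nu^2\mathcal B}P,$$
whose values are bounded operators on $X_\eta$. We claim that
$$\|E_n(\nu)\|\le Cn^{-1}e^{-cn(\operatorname{Re}\nu)^2}\qquad\text{for }|\operatorname{Im}\nu|\le n^{-1/2}.\tag{3.2}$$

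For small $|\nu|$, analytic perturbation theory in $\nu^2$ gives
$$M(\nu)^n=\Phi_\nu m_\nu^nP_\nu+O(e^{-c_1n}),\qquad \Phi_\nu=\Phi+O(\nu^2),\qquad P_\nu=P+O(\nu^2).$$
By Duhamel's formula and (2.2), the $3\times3$ matrix $m_\nu$ equals $\exp(-T_\star\nu^2\mathcal B+O(\nu^4))$. By (A5) the symmetric part of $\mathcal B$ is positive definite. Hence
$$\|E_n(\nu)\|\le C(|\nu|^2+n|\nu|^4)e^{-2cn(\operatorname{Re}\nu)^2}+Ce^{-c_1n},$$
which implies (3.2).

For large $|\nu|$, Duhamel's formula around $e^{tA(\triangle-\nu^2)}$ gives $\|M(\nu)\|\le e^{-c|\nu|^2}$. On the remaining compact range, (A4) gives $\|M(\nu)^n\|\le Ce^{-c_1n}$ in a complex neighborhood. This proves (3.2).

By Cauchy's estimate, $\int_{\mathbb R}\|E_n\|\,d\nu\le Cn^{-3/2}$ and $\int_{\mathbb R}\|E_n''\|\,d\nu\le Cn^{-1/2}$. The convolution kernel therefore has norm at most $C\min(n^{-3/2},n^{-1/2}s^{-2})$, and the integral of this over $s$ is $O(n^{-1})$. ∎

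## 4. Derivation of the filament law

### 4.1. Formal derivation

We proceed in three steps.

**1. Tubular coordinates.** Let $\partial_s=\varepsilon\partial_\ell$ be the arclength derivative on $\Gamma^\varepsilon$. Write $\partial_\tau X=N\mathsf v$ and $\Omega=n_2\cdot\partial_\tau n_1$. Differentiating (2.4) gives $\partial_sx=\mathsf jn_0+\varepsilon\varpi NJy$, where $\mathsf j=1-\varepsilon\kappa\cdot y$. With $D=n_0\cdot\nabla_x=\mathsf j^{-1}(\partial_s-\varepsilon\varpi\partial_\varphi)$ we obtain
$$\begin{aligned}\triangle&=\triangle_y-\varepsilon\mathsf j^{-1}\kappa\cdot\nabla_y+D^2,\\ \partial_t|_x&=\partial_t-\varepsilon\mathsf v\cdot\nabla_y-\varepsilon^2\Omega\,\partial_\varphi-\varepsilon^2\big(n_0\cdot(\partial_\tau N)y\big)D.\end{aligned}\tag{4.1}$$
We insert $W+\varepsilon W_1+\varepsilon^2W_2$, evaluated at $\vartheta=\omega t$, into (1.1). The $W_j$ may depend smoothly on the point of $\Sigma$ and on $\tau$.

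**2. First order.** The terms of order $\varepsilon$ give
$$\mathcal PW_1=A(\kappa\cdot\Phi)-\mathsf v\cdot\Phi .\tag{4.2}$$
By Lemma 3.2 this is solvable precisely if $\mathsf v=(\gamma_1+\gamma_2J)\kappa$, which is the first equation of (2.3). We define $W_1$ by $\mathcal P^{-1}$. It is linear in $\kappa$ and satisfies $W_1(R_\gamma\kappa)=\mathcal R_\gamma W_1(\kappa)$.

**3. Second order.** The terms of order $\varepsilon^2$ give
$$\mathcal PW_2=A\big(\partial_\ell\varpi\,\Phi_3+\varpi^2\partial_\vartheta^2W\big)+F(\kappa)-\Omega\Phi_3,\tag{4.3}$$
where
$$F(\kappa)=\mathsf v\cdot\nabla W_1-A\,\kappa\cdot\nabla W_1-A(\kappa\cdot y)\,\kappa\cdot\nabla W+\tfrac12D^2f(W)(W_1,W_1).$$
The map $F$ is quadratic in $\kappa$, and $F(R_\gamma\kappa)=\mathcal R_\gamma F(\kappa)$. Taking $\gamma=\pi$ in (3.1) shows that the first two components of $\Pi F$ vanish. The third component is rotation invariant, so
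$$\Pi F(\kappa)=\gamma_4|\kappa|^2e_3\tag{4.4}$$
for some $\gamma_4\in\mathbb R$. Hence (4.3) is solvable precisely if the second equation of (2.3) holds. We define $W_2$ by $\mathcal P^{-1}$. Note that the velocity receives no correction at this order.

### 4.2. Modulated approximate solutions

We now allow a small displacement $\xi\in\mathbb R^2$ and a phase shift $\theta$ which may vary on shorter scales. Let $Z=(\xi,\zeta):\Sigma\to\mathbb R^3$ solve
$$Z_t=\mathcal B\,\partial_s^2Z.\tag{4.5}$$
In the variables $(\ell,\tau)$ this is a parabolic system independent of $\varepsilon$. Its evolution operator $G$ therefore has Gaussian kernel bounds, and
$$\|\partial_s^jG(t,t')Z\|_\infty\le C(t-t')^{-j/2}\|Z\|_\infty,\qquad 0\le j\le4,\quad 0\le t'<t\le\tau_1\varepsilon^{-2}.\tag{4.6}$$

For small $\zeta$ put $\theta=\frac{\gamma_0}{\gamma_3}\log(1+\frac{\gamma_3}{\gamma_0}\zeta)$, with $\theta=\zeta$ if $\gamma_3=0$. Then $z=(\xi,\theta)$ satisfies $z_t=\mathcal Bz_{ss}+\gamma_3\theta_s^2e_3$. By (2.2) and (3.1), the function
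$$F_3=A(z_{ss}\cdot\Phi)+A(\xi_s\cdot\nabla-\theta_s\partial_\vartheta)^2W-z_t\cdot\Phi$$
has $\Pi F_3=0$. So $W_3=\mathcal P^{-1}F_3$ exists. It is the sum of a linear form in $z_{ss}$ and a quadratic form in $z_s$, with coefficients in $\mathcal X$. Define
$$\bar u=\big(W+\varepsilon W_1+\varepsilon^2W_2+W_3\big)(y-\xi,\omega t+\theta).\tag{4.7}$$
In the localized case we extend $\bar u$ to $\mathbb R^3$ in the same way as $U^\varepsilon$.

**Lemma 4.1 (Residual).** *Let $\mu_j=\|\partial_s^jZ(t)\|_\infty$ be sufficiently small for $0\le j\le4$. Then*
$$|\bar u-U^\varepsilon|\le\chi(y)(\varepsilon+\mu_0+\mu_1+\mu_2),\tag{4.8}$$
$$|\bar u_t-A\triangle\bar u-f(\bar u)|\le\chi(y)\,\mathsf r,\qquad \mathsf r=\varepsilon^3+\varepsilon^2\mu_0+\varepsilon\mu_1+\mu_3+\mu_4 .\tag{4.9}$$
*In the localized case both bounds hold on $\mathbb R^3$ with a constant in place of $\chi$.*

*Proof.* Estimate (4.8) is immediate. For (4.9), insert (4.7) into (4.1). Expand $\mathsf j^{-1}$ and $f$ by Taylor's formula, and eliminate time derivatives of $Z$ by (4.5), using $[\partial_t,\partial_s]=O(\varepsilon^2)\partial_s$. Each term is bounded by $\chi$ times a monomial in $\varepsilon,\mu_1,\dots,\mu_4$. Give $\varepsilon$ the weight $1$ and $\mu_j$ the weight $j$.

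The terms of weight $0$ and $1$ cancel by the equation for $W$ and by (4.2), since these equations are invariant under the shift in (4.7). The terms of weight $2$ are of three kinds.

- The pure $\varepsilon^2$ terms cancel by (4.3) up to $O(\chi\varepsilon^2\mu_0)$. This error comes from replacing $y$ by $y-\xi$ in $\kappa\cdot y$ and in $\partial_\varphi$.
- The mixed terms are $O(\chi\varepsilon\mu_1)$.
- The terms without $\varepsilon$ sum to $\mathcal PW_3-F_3=0$.

A monomial of weight at least $3$ contains one of the factors $\varepsilon^3$, $\varepsilon\mu_1$, $\varepsilon\mu_2$, $\mu_3$, $\mu_4$, $\mu_1^3$, $\mu_1\mu_2$, $\mu_2^2$. The Landau–Kolmogorov inequalities give
$$\mu_1^3\le C\mu_0^2\mu_3,\qquad \mu_1\mu_2\le C\mu_0\mu_3,\qquad \mu_2^2\le C\mu_1\mu_3 .$$
Hence all these factors are $O(\mathsf r)$. In the localized case the cut-off adds only terms of size $O(e^{-c/\varepsilon})$. ∎

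## 5. Validity of the filament law

Let $\mathcal T(t)=\mathbb R^3$ in the localized case, and $\mathcal T(t)=\{r\le R_\varepsilon\}$ in the spiral case. From now on, for a function at time $t$,
$$\|v\|_\eta=\sup_{\mathcal T(t)}e^{-\eta r}|v|.$$
Take $t_0\in T_\star\mathbb N$ with $t_0\ge1$, and put $t_n=nt_0$. Let $P_n$ be the projection $P$ taken over the normal discs of (2.4) at time $t_n$. We extend $\Phi(y,0)$ by zero outside these discs.

### 5.1. One time step

**Lemma 5.1 (Linear estimate at the curved scroll wave).** *For $\eta\in I$ there is a constant $C_0$, independent of $t_0$, with the following property. For every $t_0$ there are $\delta_3,\varepsilon_0>0$ such that the estimates below hold whenever $\varepsilon\le\varepsilon_0$, $|Q|\le\sup|Df|$ and $|Q-Df(U^\varepsilon)|\le\delta_3$. In the spiral case the last bound is only required for $r\le2R_\varepsilon$.*

*If $\mathcal S_Q$ is the evolution operator of $v_t=A\triangle v+Qv$ on $\mathbb R^3$, and $v$ vanishes outside $\mathcal T$ at the initial time, then*
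$$\|\mathcal S_Q(t,t')v\|_\eta\le C_0\|v\|_\eta,\qquad t_n\le t'\le t\le t_{n+1},\tag{5.1}$$
$$\big\|\mathcal S_Q(t_{n+1},t_n)v-\big(G(t_{n+1},t_n)P_nv\big)\cdot\Phi(y,0)\big\|_\eta\le C_0t_0^{-1}\|v\|_\eta .\tag{5.2}$$

*Proof.* Fix $t_0$. Consider any sequence with $\varepsilon\to0$ and $\delta_3\to0$, and with arbitrary times, coefficients $Q$, data $\|v\|_\eta=1$ and points $x_0\in\mathcal T(t)$. It suffices to show that the weighted values at $x_0$ obey the bounds of Lemma 3.3 in the limit. We may assume that $r(x_0)$ is bounded or tends to infinity.

Introduce Cartesian coordinates $(y,s)$ by the frame at a point of $\Gamma^\varepsilon(t_n)$ nearest to $x_0$, and fix $R>0$. Uniformly on $B_R(x_0)\times[t_n,t_{n+1}]$,
$$Q-Df(W(y,\omega t))\to0,\qquad \eta\,(r-|y|)\to0 .$$
In the spiral case, and when $r(x_0)$ is bounded, this holds because the tubular and the Cartesian coordinate $y$ differ by $o(1)$; note that $\varepsilon R_\varepsilon^2\to0$. In the remaining case $\eta=0$, and both coefficients tend to $Df(v_\infty)$.

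Duhamel's formula and the Gaussian bounds now give
$$e^{-\eta r(x_0)}\big|\mathcal S_Qv-\mathcal S(v1_{B_R(x_0)})\big|(x_0)\le o(1)+C(t_0)e^{-R}.$$
The function $v1_{B_R(x_0)}$ has norm at most $1+o(1)$ in the sense of Lemma 3.3. Letting $R\to\infty$ proves (5.1).

For (5.2) we must also compare the two projected terms at $x_0$. If $r(x_0)\to\infty$, both have weighted size $O(e^{-\eta r}|\Phi|)$, which tends to zero. If $r(x_0)$ is bounded, we use that the kernel of $G(t_{n+1},t_n)$, in arclength, converges locally uniformly to the kernel of $e^{t_0\mathcal B\partial_s^2}$, and that $\mathsf j\to1$ locally. The contributions from outside $B_R(x_0)$ tend to zero as $R\to\infty$, uniformly in $\varepsilon$, by the Gaussian bounds and the decay of $\Psi$ in Lemma 3.1. Hence the two terms agree in the limit. ∎

### 5.2. The nonlinear estimate

**Theorem 5.2 (A-priori estimate).** *Assume (A1)–(A5). In the spiral case fix $\alpha\in(0,1]$ and $\eta\in I$. There is $C>0$ such that the following holds for all sufficiently small $\delta_1>0$ and all $\varepsilon\le\varepsilon_0(\delta_1)$.*

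*Let $u$ solve (1.1) in $\mathcal T(t)$ for $0\le t\le t^*\le\tau_1\varepsilon^{-2}$, with $|u-U^\varepsilon|\le\delta_1$ there. Let $|u-U^\varepsilon|\le\delta$ at $t=0$, where $\delta\le\delta_1/(4C)$ in the localized case and $\delta\le\varepsilon^\alpha$ in the spiral case. Then in $\mathcal T(t)$*
$$|u-U^\varepsilon|\le C(\delta+\varepsilon)e^{\eta_\star r},\tag{5.3}$$
*and in the spiral case also*
$$|u-U^\varepsilon|\le C(\delta+\varepsilon)e^{\eta r}+C\delta_1e^{-\eta(R_\varepsilon-r)}.\tag{5.4}$$

*Proof.* Until $t_0$ is fixed in Step 3, constants $C$ do not depend on it. In Steps 1 and 2, $\eta$ stands for either of the two weights.

**1. Definition of the modulation.** Let $\beta_\varepsilon=1$ in the localized case and $\beta_\varepsilon=\beta(r-R_\varepsilon+1)$ in the spiral case. Put $w=\beta_\varepsilon(u-\bar u)$, where $\bar u$ is given by (4.7) and $Z$ is defined recursively by
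$$Z(t)=\sum_{k<n}G(t,t_k)P_kw(t_k),\qquad t_n\le t<t_{n+1}.\tag{5.5}$$
Thus $Z$ solves (4.5) between the times $t_n$. At $t_{n+1}$ it jumps by $Y_n=G(t_{n+1},t_n)P_nw(t_n)$.

Let $\bar\mu=\delta_1$ in the localized case and $\bar\mu=\varepsilon^{\alpha/2}$ in the spiral case. We assume inductively that $\mu_j\le\bar\mu$ for $j\le4$; Step 3 recovers this. By (4.8) we then have $|u-\bar u|\le C\delta_1$ in $\mathcal T$. In the spiral case this uses $\chi=O(\varepsilon^{-\alpha/4})$ on $\mathcal T$.

**2. A recursion for the error.** Put $Q=\int_0^1Df(\bar u+\lambda(u-\bar u))\,d\lambda$ in $\mathcal T$. In the spiral case extend $Q$ by $Df(U^\varepsilon)$ up to $r=2R_\varepsilon$, and by zero beyond. Lemma 5.1 applies once $\delta_1$ is small in terms of $t_0$. Between the jumps,
$$\begin{aligned}w_t-A\triangle w-Qw={}&-\beta_\varepsilon\big(\bar u_t-A\triangle\bar u-f(\bar u)\big)\\&+(\partial_t\beta_\varepsilon+A\triangle\beta_\varepsilon)(u-\bar u)-2A\operatorname{div}\big((u-\bar u)\otimes\nabla\beta_\varepsilon\big).\end{aligned}$$
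By (4.9) and (5.1), the first line contributes at most $Ct_0\sup\mathsf r$ to $\|w\|_\eta$ during one step. The second line is absent in the localized case. In the spiral case it is supported in $R_\varepsilon-1\le r\le R_\varepsilon$. The Gaussian bounds for the heat kernel and its gradient show that it contributes at most $C(t_0)\delta_1e^{-\eta R_\varepsilon}$.

Let $e_n=\|w(t_n)\|_\eta$. By (4.6), $|\partial_s^jY_n|\le Ct_0^{-j/2}e_n$. By (4.7), the jump of $\bar u$ at $t_{n+1}$, multiplied by $\beta_\varepsilon$, equals $Y_n\cdot\Phi(y,0)$ up to an error of weighted norm
$$C\big(t_0^{-1/2}+\bar\mu+o(1)\big)e_n,$$
where $o(1)$ refers to $\varepsilon\to0$. This jump cancels the neutral term in (5.2). For large $t_0$ and small $\delta_1,\varepsilon$ we obtain
$$e_{n+1}\le\tfrac12e_n+g_n,\qquad \sup_{[t_n,t_{n+1})}\|w\|_\eta\le C_0e_n+g_n,\tag{5.6}$$
where
$$g_n=Ct_0\sup_{[t_n,t_{n+1})}\mathsf r+C(t_0)\delta_1e^{-\eta R_\varepsilon}.$$
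The last term is omitted in the localized case.

**3. Summation.** Take $\eta=\eta_\star$. In the spiral case $e^{-\eta_\star R_\varepsilon}=\varepsilon^3$. From (5.5) and (4.6), on $[t_n,t_{n+1})$,
$$\mu_j\le C\sum_{k<n}e_k\big((n-k)t_0\big)^{-j/2}.\tag{5.7}$$
With $\mathsf k(t)=\varepsilon^2+\varepsilon t^{-1/2}+t^{-3/2}$ this yields
$$e_{n+1}\le\tfrac12e_n+Ct_0\sum_{k<n}\mathsf k\big((n-k)t_0\big)e_k+C(t_0)\varepsilon^3 .$$
For every $\Lambda>0$,
$$t_0\sum_{l\ge1}\mathsf k(lt_0)e^{-\Lambda\varepsilon^2lt_0}\le\Lambda^{-1}+\sqrt\pi\,\Lambda^{-1/2}+3t_0^{-1/2}.$$
Fix $t_0$ and $\Lambda$ so large that $C$ times the right-hand side is at most $\frac14$. Multiply the recursion by $e^{-\Lambda\varepsilon^2t_{n+1}}$ and sum. There are at most $\tau_1\varepsilon^{-2}$ steps, and $e_0\le\delta+C\varepsilon$. Therefore
$$\sum_ke_k\le C(\delta+\varepsilon).$$
This holds for every partial sum for which the inductive hypothesis is available. By (5.7), the values of $Z$ on the next interval only involve those $e_k$ which are already estimated. They satisfy $\mu_j\le C(\delta+\varepsilon)\le\bar\mu$, which closes the induction.

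**4. Conclusion.** We now know $\mathsf r\le C(\delta+\varepsilon)$. Estimates (5.6) and (4.8) give (5.3) where $\beta_\varepsilon=1$. Applying (5.6) with the second weight gives
$$\|w\|_\eta\le C(\delta+\varepsilon)+C\delta_1e^{-\eta R_\varepsilon},$$
and hence (5.4). Where $\beta_\varepsilon\neq1$, both estimates follow from $|u-U^\varepsilon|\le\delta_1$. ∎

*Proof (of Theorem 2.6).* Fix $\delta_1$ as in Theorem 5.2, and take $\delta_0,\varepsilon_0\le\delta_1/(4C)$. As long as $\|u-U^\varepsilon\|_{L^\infty}\le\delta_1$, estimate (5.3) with $\eta_\star=0$ improves this bound to $\delta_1/2$. By continuity it holds up to time $\tau_1\varepsilon^{-2}$. ∎

*Proof (of Theorem 2.7).* We first note a rigidity property. Let $R_1=2\pi/|k_\star|$. Whenever $B_{R_1}(x')\subset B_K(x)$, any two plane waves $p,p'$ satisfy
$$\sup_{B_K(x)}|p-p'|\le C_1K\sup_{B_{R_1}(x')}|p-p'|.\tag{5.8}$$
To see this, put $x'=0$. The map from the compact set of parameters $(k,\theta)$ to $C(\overline{B_{R_1}})$ is an immersion, because $u_\infty$ is nonconstant. Two parameters have the same image only if they are related by a shift or reflection symmetry of $u_\infty$. By compactness, the distance of the parameters modulo these symmetries is at most $C\sup_{B_{R_1}}|p-p'|$. This gives (5.8).

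Apply Theorem 5.2 with $\eta=\alpha\eta_\star/6$, and fix $\delta_1$. As long as $|u-U^\varepsilon|\le\delta_1$ in $\mathcal T$, estimate (5.4) gives
$$|u-U^\varepsilon|\le C\varepsilon^{\alpha/2}+C\delta_1e^{-\eta(R_\varepsilon-r)}.\tag{5.9}$$
Let $r(x,t)=R_\varepsilon$. On $B_K(x)$, the function $u$ is within $\delta_2$ of a plane wave $p$ by b). By (A2$_{\rm sp}$), $U^\varepsilon$ is within $o(1)$ of a plane wave $p'$ there. This ball contains a ball of radius $R_1$ on which $r\le R_\varepsilon-K+2R_1$. Hence (5.8) and (5.9) give, on $B_K(x)$,
$$|u-U^\varepsilon|\le(1+C_1K)\big(\delta_2+o(1)\big)+CC_1K\delta_1e^{-\eta(K-2R_1)}.$$
Choose $K$ large, then $\delta_2$ small, then $\varepsilon_0$ small. The right-hand side is then at most $\delta_1/2$, and so is the right-hand side of (5.9) for $r\le R_\varepsilon-K$. Thus $|u-U^\varepsilon|\le\delta_1/2$ throughout $\mathcal T$. By continuity, (5.3) and (5.9) hold up to $t^*$, and they imply the assertions. ∎

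## 6. Scroll waves in the complex Ginzburg–Landau equation

In this section $C$ and $c$ are absolute constants. Constants $C'$ may depend on the spiral and the filament, but not on $\varepsilon$. By the maximum principle $|v_\star|\le1$ and $|u|\le2$. So $u$ is global, and its derivatives are bounded by absolute constants for $t\ge1$.

### 6.1. Amplitude and phase

Where $u\ne0$, write $u=e^{a+i\phi}$ locally, and put
$$\varrho=|u|^2,\quad \psi=\phi-qa,\quad p=\nabla\psi,\quad g=\nabla a,\quad k=\nabla\phi=p+qg,\quad \mathsf s=1-\varrho-|k|^2 .$$
With $\Box=\partial_t-\triangle$, equation (2.6) becomes
$$\Box a=|g|^2+\mathsf s,\qquad \Box\psi=q|p|^2+2(1+q^2)\,g\cdot p+q(1+q^2)|g|^2 .\tag{6.1}$$
For $V=(p,g)$ define
$$\mathcal K=|\mathsf s|+|V|+|\nabla V|+|\nabla^2V|,\qquad \mathcal D=|\mathsf s|+|g|+|\nabla V|+|\nabla^2V|.$$
Note that $\mathcal D$ does not contain $|p|$. It vanishes on every plane wave solution of (2.6).

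Let $R_0$ be large, depending on the spiral and the filament but not on $\varepsilon$. Let $C_\star$ be the absolute constant fixed in Lemma 6.1, and let $\delta_1$ be as in Theorem 5.2 with $\alpha=\frac12$. We work on an interval $[0,t^*]$, $t^*\ge2$, on which
$$\begin{aligned}&|u-U^\varepsilon|\le\delta_1&&\text{for } r\le R_\varepsilon,\\ &u\ne0\ \text{ and }\ \mathcal K\le\varkappa:=2C_\star k_\star&&\text{for } r\ge R_0,\ t\ge1 .\end{aligned}\tag{6.2}$$
We take $c_0$ so small that $\varkappa$ is small. We first collect what is known near the filament and for short times.

By (4.1), $U^\varepsilon$ solves (2.6) for $r\le r_0/(2\varepsilon)$ up to an error $O(\varepsilon)$, together with its derivatives. Theorem 5.2 and parabolic regularity give
$$|\nabla^j(u-U^\varepsilon)|\le C'(\delta+\varepsilon)\qquad(t\ge1)\tag{6.3}$$
for each fixed $j$ on each fixed bounded range of $r$. By Gronwall's lemma and the Gaussian bounds, (6.3) also holds for $r\le6R_\varepsilon$ on each fixed bounded time interval. This second statement does not use (6.2).

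Next let $\varepsilon\to0$, and translate the initial data by points with $r\to\infty$. Along a subsequence they converge locally uniformly to $\sqrt{1-k_\star^2}\,e^{i(k\cdot x+\theta)}$ with $|k|\le k_\star$. The solution with these data has $p=k$, $g=0$, and a spatially constant $\mathsf s\in[0,k_\star^2]$.

Combine this with (6.3) and the asymptotics of the spiral. For large $R_0$ and small $\varepsilon$, we find that $u\neq0$ for $r\ge R_0$, $t\le2$, and that
$$|V|\le2k_\star,\qquad |\mathsf s|+|g|+\sum_{j=1}^4\big(|\nabla^jV|+|\nabla^j\mathsf s|\big)\le2k_\star^2\tag{6.4}$$
on the layer $\{R_0\le r\le R_0+5,\ t\ge1\}\cup\{r\ge R_0,\ 1\le t\le2\}$. In particular, (6.2) holds for $t^*=2$.

### 6.2. A uniform bound for the wavenumber

**Lemma 6.1 (Gradient bound).** *For a suitable absolute constant $C_\star$ and small $c_0$, conditions (6.2) imply*
$$\mathcal K\le C_\star k_\star,\qquad |g|\le Ck_\star^2\qquad\text{for }r\ge R_0,\ 1\le t\le t^* .$$

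*Proof.* Until the end of Step 4, constants do not depend on $C_\star$, provided $\varkappa$ is small.

**1. A corrected energy density.** Differentiating (6.1) gives
$$\Box p=O(\varkappa\mathcal D),\qquad \Box g=-2\varrho g+\nabla(|g|^2-|k|^2),\qquad \Box\mathsf s=-2\varrho\mathsf s+O(\varkappa\mathcal D).\tag{6.5}$$
Moreover, $\nabla\Box p$ and $\nabla\Box g+2\varrho\nabla g$ are $O(\varkappa\mathcal D)$. Hence $B_0=\mathsf s^2+|g|^2+|\nabla V|^2$ satisfies
$$\Box B_0\le-c\big(\mathsf s^2+|g|^2+|\nabla g|^2+|\nabla^2V|^2\big)+C\varkappa\mathcal D^2 .$$
Put
$$F=\tfrac12|p|^2,\qquad E=-2(1+q^2)\varrho^{-1}p\otimes p,\qquad H=-\tfrac12E:\nabla g .$$
Then $E=O(\varkappa^2)$, while $\nabla E$, $\nabla^2E$ and $\Box E$ are $O(\varkappa\mathcal D)$. Write $|k|^2-|g|^2=2F+B_1$ with $B_1=2q\,p\cdot g+(q^2-1)|g|^2$. From (6.1) and (6.5),
$$\begin{aligned}\Box F&=-|\nabla p|^2+2q\,p\cdot\nabla F-\varrho E:\nabla g+O(\varkappa\mathcal D^2),\\ \Box H&=\varrho E:\nabla g+E:\nabla^2F+\tfrac12E:\nabla^2B_1+O(\varkappa\mathcal D^2).\end{aligned}$$
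The terms $\varrho E:\nabla g$, which are only linear in $\mathcal D$, cancel in the sum.

Call an expression *negligible* if it has the form $O(\varkappa\mathcal D^2)+\partial_i\partial_jG_{ij}$ with $G=O(\varkappa^2\mathcal D)$. The following expressions are negligible.

- $E:\nabla^2B$ and $\operatorname{div}(E\nabla B)$ for $B\in\{B_0,B_1,H\}$. Indeed $|B|+|\nabla B|=O(\mathcal D)$, so both equal $\partial_i\partial_j(E_{ij}B)+O(\varkappa\mathcal D^2)$.
- $\operatorname{div}(E\nabla F)-E:\nabla^2F$ and $p\cdot\nabla B_0$, which are $O(\varkappa\mathcal D^2)$.
- $p\cdot\nabla H=-\frac12\partial_l\partial_i(p_lE_{ij}g_j)+O(\varkappa\mathcal D^2)$.

Hence $\mathcal E=F+H+B_0$ satisfies $\mathcal E\ge c(|V|^2+\mathsf s^2)$ and, with $b=2qp$,
$$\mathcal E_t-\operatorname{div}\big((I_3+E)\nabla\mathcal E\big)-b\cdot\nabla\mathcal E+c\mathcal D^2\le\partial_i\partial_jG_{ij},\qquad |G|\le C\varkappa^2\mathcal D.\tag{6.6}$$

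**2. Cutting out the core.** Multiply each of $\mathcal E,E,b,\mathcal D,G$ by $1-\beta(r-R_0)$, and keep the names. Let $\lambda=\beta(r-R_0-1)$. Where the cut-off is not constant, $\lambda=1$ and every term of (6.6) is $O(k_\star^2)$ by (6.4). Also $\mathcal E=O(k_\star^2)$ on the support of $\lambda$. Therefore, on all of $\mathbb R^3$,
$$\mathcal E_t-\operatorname{div}\big((I_3+E)\nabla\mathcal E\big)-b\cdot\nabla\mathcal E+\lambda\mathcal E+c\mathcal D^2\le\partial_i\partial_jG_{ij}+Ck_\star^2\lambda,\tag{6.7}$$
and $|\nabla E|^4+|\nabla b|^2+\lambda^2\le C(\mathcal D^2+\lambda)$.

**3. The adjoint equation.** Fix $x_1\in\mathbb R^3$ and $t'\in[1,t^*]$. Solve backwards on $[1,t']$
$$-\varsigma_t=\operatorname{div}\big((I_3+E)\nabla\varsigma\big)-\operatorname{div}(b\varsigma)-\lambda\varsigma,\qquad \varsigma(x,t')=c_1e^{-\langle x-x_1\rangle},$$
where $\langle x\rangle=\sqrt{1+|x|^2}$ and $c_1$ normalizes the mass to $1$. The function $\varsigma e^{\langle x-x_1\rangle}$ solves a scalar parabolic equation with smooth bounded coefficients. On $[1,t']$ it lies between two positive constants and has bounded derivatives. This justifies all integrations by parts below. Integrating the equation gives
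$$\int\varsigma(x,1)\,dx+\iint\lambda\varsigma=1 .$$

Put $\mathsf h=\log\varsigma$ and
$$\mathcal I=\int|\nabla\mathsf h|^2\varsigma\,dx,\qquad \mathcal J=\int\big(|\nabla^2\mathsf h|^2+|\nabla\mathsf h|^4\big)\varsigma\,dx .$$
Integrating $\int|\nabla\mathsf h|^4\varsigma=\int|\nabla\mathsf h|^2\nabla\mathsf h\cdot\nabla\varsigma$ by parts gives $\mathcal J\le C\int|\nabla^2\mathsf h|^2\varsigma$. The Fisher information $\mathcal I$ satisfies
$$-\mathcal I_t=-\int\big(2\triangle\mathsf h+|\nabla\mathsf h|^2\big)(-\varsigma_t)\,dx .$$
We insert the four terms of the adjoint equation.

- The Laplacian contributes $-2\int|\nabla^2\mathsf h|^2\varsigma$, by the classical identity for the heat flow.
- The term with $E$ contributes at most $C\varkappa^2\mathcal J+C(\int|\nabla E|^4\varsigma)^{1/4}\mathcal J^{3/4}$.
- The term with $\lambda$ contributes at most $C(\int\lambda^2\varsigma)^{1/2}\mathcal J^{1/2}$.
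- The drift contributes at most $C(\int|\nabla b|^2\varsigma)^{1/2}\mathcal J^{1/2}$. Here $b$ itself drops out, because
$$\int(b\cdot\nabla\mathsf h)\big(2\triangle\mathsf h+|\nabla\mathsf h|^2\big)\varsigma=\int\big(|\nabla\mathsf h|^2\operatorname{div}b-2\,\partial_ib_j\,\partial_i\mathsf h\,\partial_j\mathsf h\big)\varsigma .$$

By Young's inequality, $-\mathcal I_t+c\mathcal J\le C\int(\mathcal D^2+\lambda)\varsigma$. Since $\mathcal I(t')\le1$, we conclude that
$$\iint\frac{|\nabla^2\varsigma|^2}{\varsigma}\le C\int_1^{t'}\mathcal J\,dt\le C(1+\mathsf D),\qquad \mathsf D:=\iint\mathcal D^2\varsigma .\tag{6.8}$$

**4. Duality.** Multiply (6.7) by $\varsigma$ and integrate. By (6.4) at $t=1$, the Cauchy–Schwarz inequality and (6.8),
$$\int\mathcal E\varsigma\,dx\Big|_{t=t'}+c\,\mathsf D\le Ck_\star^2+C\varkappa^2\,\mathsf D^{1/2}(1+\mathsf D)^{1/2}.$$
For small $\varkappa$ the last term is at most $c\,\mathsf D+C\varkappa^4$. Since $x_1$ and $t'$ are arbitrary, $V$ and $\mathsf s$ have $L^2$ norm at most $C(k_\star+\varkappa^2)$ on every unit ball in $\{r\ge R_0+1\}$, at every time in $[1,t^*]$.

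The function $V$ solves a linear parabolic system whose coefficients and their derivatives are bounded by absolute constants. Also $|\nabla\mathsf s|\le C(|V|+|\nabla V|)$. Interior estimates, together with (6.4) on the layer, give $\mathcal K\le C_2(k_\star+\varkappa^2)$ with an absolute constant $C_2\ge2$.

Choose $C_\star=2C_2$, and then $c_0$ so small that $\varkappa^2\le k_\star$. This proves the first claim. Finally, $\Box g+2\varrho g=O(k_\star^2)$ by (6.5). The maximum principle and (6.4) give $|g|\le Ck_\star^2$. ∎

### 6.3. The collisions stay away from the filament

**Lemma 6.2 (Barrier).** *For small $c_0$, conditions (6.2) imply $|u-U^\varepsilon|\le C'\varepsilon^{1/10}$ for $r\le R_\varepsilon$ and $t\le t^*$.*

*Proof.* For $r\le R_0$ this follows from (5.3), and for $t\le1$ from Gronwall's lemma. We treat the remaining region in three steps.

**1. A crude upper bound for the phase.** By isotopy extension, $\mathsf e$ extends to a smooth family $\mathsf e(\cdot,\tau)$ which equals $e^{-i\varphi}$ near $\Gamma(\tau)$ and $1$ near infinity. The function
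$$\tilde\psi=\psi-\arg\mathsf e(\varepsilon x,\varepsilon^2t)$$
has a single-valued branch on $\{r\ge R_0\}$. We obtain it by continuation from the branch close to $\phi_\star(\mathsf d)-qa_\star(\mathsf d)$ at $t=0$.

For small $\varepsilon$, the derivatives of $\arg\mathsf e$ that occur in (6.1) are $O(1/R_0)$. By Lemma 6.1, there is a bounded vector field $b'$ with
$$\Box\tilde\psi-b'\cdot\nabla\tilde\psi\le Cqk_\star^4+C/R_0\le qk_\star^2=\omega .$$
On $\{t=1\}$ and on $\{r=R_0\}$ we have $\tilde\psi\le\omega t+C'$. By the maximum principle this holds for all $r\ge R_0$.

Denote the quantities belonging to $U^\varepsilon$ by bars. On the region
$$\mathcal O=\{R_0\le r\le6R_\varepsilon,\ 1\le t\le t^*\}$$
put $\hat a=a-\bar a$, $\hat\psi=\psi-\bar\psi$ and $h=e^{q\hat\psi}-1$. Since $\bar\psi=\omega t-\varphi+\phi_\star(r)-qa_\star(r)$ and $\eta_\star=qk_\star$, we have shown
$$1+h\le C'e^{1.1\,\eta_\star r}.\tag{6.9}$$

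**2. The weight.** Put $L=1/\eta_\star$ and
$$m(r)=\varepsilon^{2/5}e^{\eta_\star r/10}+e^{\eta_\star(3r/2-2R_\varepsilon)}.$$
Consider the points of $\mathcal O$ within distance $2L$ of its lateral boundary, and those with $t\le1+2L^2$. At these points, for small $\varepsilon$,
$$|h|+L|\nabla h|+k_\star^{-2}\big(|\hat a|+|\nabla\hat a|\big)\le m.\tag{6.10}$$
Near $r=R_0$ and for short times this follows from (6.3). Near $r=6R_\varepsilon$ it follows from (6.9) and Lemma 6.1, because there $m\ge c\,e^{7\eta_\star R_\varepsilon}$.

For large $R_0$, the vector $\bar p+k_\star\nabla r$ and the numbers $\triangle r$, $r_t$ and $\bar g$ are as small as we wish. For $\mu\in\{\frac1{10},\frac32\}$ we have $2\mu-\mu^2\ge0.19$. Hence
$$\Box m-2q\,\bar p\cdot\nabla m\ge\tfrac1{10}\eta_\star^2\,m.\tag{6.11}$$

**3. The comparison.** Let $\mathcal N=\sup_{\mathcal O}(|h|+L|\nabla h|)/m$, which is finite. We have
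$$|\nabla\hat\psi|\le Ck_\star\mathcal Nm .$$
Where $h\ge-\frac12$, this follows from $\nabla h=q(1+h)\nabla\hat\psi$. Elsewhere it follows from $|\nabla\hat\psi|\le Ck_\star\le2Ck_\star|h|$.

Subtracting the amplitude equations gives
$$\Box\hat a+\mathsf c\,\hat a+O(k_\star)\cdot\nabla\hat a=O\big(k_\star|\nabla\hat\psi|\big)+O(C'\varepsilon),\qquad 1\le\mathsf c\le3 .$$
The operator on the left maps $m$ to a function at least $m/2$. The maximum principle, (6.10) and interior estimates on unit cylinders give
$$|\hat a|+|\nabla\hat a|\le Ck_\star^2(1+\mathcal N)m .$$

Subtracting the phase equations, we find that the quadratic term disappears from the equation for $h$:
$$\Box h-2q\,\bar p\cdot\nabla h=q(1+h)\,\mathrm{Err},\qquad |\mathrm{Err}|\le Ck_\star|\nabla\hat a|+Ck_\star^2|\nabla\hat\psi|+C'\varepsilon .$$
By Lemma 6.1, $|\mathrm{Err}|\le Ck_\star^3$. By the preceding estimates, also $|\mathrm{Err}|\le Ck_\star^3(1+\mathcal N)m$. Use the first bound for $h\,\mathrm{Err}$ and the second for $\mathrm{Err}$. The right-hand side of the equation is then at most $Cqk_\star^3(1+\mathcal N)m$ in modulus. By (6.10) and (6.11),
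$$|h|\le\big(1+C(k_\star/q)(1+\mathcal N)\big)m .$$

On parabolic cylinders of size $L$ the rescaled drift is bounded, and $m$ varies by a bounded factor. The interior gradient estimate therefore gives the same bound for $L|\nabla h|$, up to an absolute factor. Thus
$$\mathcal N\le C+Cc_0(1+\mathcal N),$$
and $\mathcal N\le C$ for small $c_0$. For $r\le R_\varepsilon$ we have $m\le\varepsilon^{1/10}+\varepsilon^{3/2}$, and the claim follows. ∎

*Proof (of Theorem 2.8).* For $A=I_2$ we have $M(\nu)=e^{-\nu^2T_\star}M(0)$ and $\mathcal B=I_3$, so (A4) and (A5) hold. Conditions (6.2) hold for $t^*=2$. For small $\varepsilon$, Lemmas 6.1 and 6.2 improve both inequalities strictly, and the bound on $\mathcal K$ keeps $|u|^2\ge\frac12$ for $r\ge R_0$. Since $u$ and its derivatives are uniformly continuous for $t\ge1$, conditions (6.2) persist up to $t^*=\tau_1\varepsilon^{-2}$. Theorem 5.2 now gives (2.5).

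By (6.2) there are no zeros with $r\ge R_0$. For $r\le R_0$, estimate (6.3) gives closeness to $U^\varepsilon$ in $C^1$, and the only zero of $v_\star$ is nondegenerate. By the implicit function theorem each normal disc contains exactly one zero. It lies within $C'(\delta+\varepsilon)$ of the center and depends smoothly on the disc. ∎

**Remark 6.3 (Spinning solitons).** Consider $u_t=\mathsf a\triangle u+f(u)$ with $\mathsf a\in\mathbb C$, $\operatorname{Re}\mathsf a>0$ and $f(e^{i\theta}u)=e^{i\theta}f(u)$. This includes the cubic-quintic equation of [5]. Let $v_\star$ be a planar spinning soliton with $v_\infty=0$ which satisfies (A3).

Gauge invariance gives $\mathcal P(iW)=0$, and hence $\mathcal P(iy_jW)=2i\mathsf a\Phi_j$ for $j=1,2$. Thus $\Pi(i\mathsf a\Phi_j)=0$. The identity $\mathsf a\operatorname{Re}\mathsf a=|\mathsf a|^2+i\mathsf a\operatorname{Im}\mathsf a$ now yields
$$\gamma_1=|\mathsf a|^2/\operatorname{Re}\mathsf a,\qquad \gamma_2=0,$$
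the values found formally for spirals in [15]. If (A4) holds and $\gamma_0>0$, then by Theorem 2.6 knotted tubes of spinning solitons move by curve shortening flow with this coefficient.

## References

[1] M. Aguareles, I. Baldomá, T. M-Seara. A rigorous derivation of the asymptotic wavenumber of spiral wave solutions of the complex Ginzburg–Landau equation. arXiv:2306.02191.

[2] I. S. Aranson, L. Kramer. The world of the complex Ginzburg–Landau equation. *Rev. Mod. Phys.* 74 (2002), 99–143.

[3] F. Bethuel, G. Orlandi, D. Smets. Convergence of the parabolic Ginzburg–Landau equation to motion by mean curvature. *Ann. of Math.* 163 (2006), 37–163.

[4] W.-J. Beyn, J. Lorenz. Nonlinear stability of rotating patterns. *Dyn. Partial Differ. Equ.* 5 (2008), 349–400.

[5] W.-J. Beyn, D. Otten. Fredholm properties and $L^p$-spectra of localized rotating waves in parabolic systems. arXiv:1612.07535.

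[6] V. N. Biktashev, I. V. Biktasheva. Dynamics of filaments of scroll waves. arXiv:1403.6654.

[7] V. N. Biktashev, A. V. Holden, H. Zhang. Tension of organizing filaments of scroll waves. *Phil. Trans. R. Soc. Lond. A* 347 (1994), 611–630.

[8] M. del Pino, R. Juneman, M. Musso, J. Wei. On the vortex filament conjecture for the Gross–Pitaevskii equation. arXiv:2609.13078.

[9] H. Dierckx, H. Verschelde. Effective dynamics of twisted and curved scroll waves using virtual filaments. arXiv:1311.2782.

[10] A. Doelman, B. Sandstede, A. Scheel, G. Schneider. The dynamics of modulated wave trains. *Mem. Amer. Math. Soc.* 199 (2009).

[11] S. D. Eidelman. *Parabolic Systems.* North-Holland, 1969.

[12] L. C. Evans. Adjoint and compensated compactness methods for Hamilton–Jacobi PDE. *Arch. Ration. Mech. Anal.* 197 (2010), 1053–1088.

[13] T. Kato. *Perturbation Theory for Linear Operators.* Springer, 1976.

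[14] A. Friedman. *Partial Differential Equations of Parabolic Type.* Prentice-Hall, 1964.

[15] M. Gabbay, E. Ott, P. N. Guzdar. Motion of scroll wave filaments in the complex Ginzburg–Landau equation. *Phys. Rev. Lett.* 78 (1997), 2012–2015.

[16] H. Henry, V. Hakim. Scroll waves in isotropic excitable media: linear instabilities, bifurcations, and restabilized states. *Phys. Rev. E* 65 (2002), 046235.

[17] R. L. Jerrard, H. M. Soner. Scaling limits and regularity results for a class of Ginzburg–Landau systems. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 16 (1999), 423–466.

[18] T. Kapitula. Multidimensional stability of planar travelling waves. *Trans. Amer. Math. Soc.* 349 (1997), 257–269.

[19] J. P. Keener. The dynamics of three-dimensional scroll waves in excitable media. *Physica D* 31 (1988), 269–276.

[20] N. Kopell, L. N. Howard. Target pattern and spiral solutions to reaction-diffusion equations with more than one space dimension. *Adv. Appl. Math.* 2 (1981), 417–449.

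[21] B. de Rijk, J. van Winden. Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations. arXiv:2601.05832.

[22] B. Sandstede, A. Scheel. Spiral waves: linear and nonlinear theory. *Mem. Amer. Math. Soc.* 285 (2023).
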